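# Nielsen kernels, convex hypersurfaces and rigidity in hyperbolic space.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We answer, in every dimension greater than two, Thurston's question of whether a geometrically finite hyperbolic manifold is determined by the metric on the boundary of its convex core. The answer is affirmative. It follows from a rigidity theorem for unbounded convex hypersurfaces, which we prove, together with a uniform stability estimate, by counting fixed points.

## 1 - Overview.

**1.1 - Nielsen kernels and their boundaries.** A geometrically finite hyperbolic manifold of infinite volume splits into its Nielsen kernel, also called its convex core, and a family of ends. In [20], Smith describes three-dimensional hyperbolic ends in terms of the Möbius structures on their ideal boundaries. An end also has a second boundary, along which it is attached to the kernel, and this boundary carries a path metric. Thurston asked whether, in dimension three, these metrics determine the manifold. For convex cocompact three-manifolds, this has recently been proven by Dular-Schlenker in [5]. We prove it in all dimensions, allowing cusps, and also for compact convex subsets with no regularity.

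Throughout, $n\geq 2$. Geometrical finiteness is understood in the sense of [3], and manifolds need not be orientable.

**Definition 1.1.1**

*Let $M=\mathbb{H}^{n+1}/\Gamma$ be a non-elementary, geometrically finite hyperbolic manifold of infinite volume. Its **Nielsen kernel** is the quotient of the convex hull of the limit set of $\Gamma$. A **kernel** of $M$ is a subset $N$ of dimension at least $n$ which is either the Nielsen kernel or a compact set whose preimage in $\mathbb{H}^{n+1}$ is convex.*

When $N$ has dimension $n+1$, $\partial N$ denotes its topological boundary. When $N$ has dimension $n$, as in the Fuchsian case, $\partial N$ denotes the union of its two sides, glued along its relative boundary.

**Theorem 1.1.2, Rigidity of kernels**

*Let $N$ and $N'$ be kernels of the $(n+1)$-dimensional manifolds $M$ and $M'$. Let $f:\partial N\to\partial N'$ be a homeomorphism which preserves the lengths of paths. If $f$ is homotopic in $M'$ to the restriction of a homotopy equivalence from $M$ to $M'$, then $f$ is the restriction of an isometry from $M$ onto $M'$.*

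**Remark 1.1.1.** Theorem 1.1.2 is proven in Section 4.2, where groups with torsion are also allowed. In particular, the metrics on the finite boundaries of the ends together determine the Möbius structures on their ideal boundaries.

**Remark 1.1.2.** For $n=2$, besides [5], the case of smooth, strictly convex boundary is due to Schlenker [19], and that of Fuchsian manifolds with arbitrary convex boundary to Prosanov [17]. We know of no earlier result of this kind for $n\geq3$.

**Remark 1.1.3.** Non-trivial deformations exist in every dimension, coming for example from Schottky groups, from bending [9], and from Gromov-Thurston manifolds [7] (see also [10] and [13]). A small bending of a Fuchsian manifold along a totally geodesic hypersurface leaves the metric of one component of $\partial N$ unchanged, so a single component does not suffice.

**Remark 1.1.4.** The proof in [5] relies on the Ahlfors-Bers parametrisation, on Weil-Petersson geometry, and on Labourie's foliation of the ends by $k$-surfaces [11]. For $n\geq 3$ there is no such parametrisation, and deformation spaces can be singular (see [9]). Nor does local rigidity near points of strict convexity (see [2]) help, since the boundary of a Nielsen kernel has no such points. Our proof uses no deformation theory.

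**1.2 - Convex hypersurfaces.** We identify $\mathbb{H}^{n+1}\cup\partial_\infty\mathbb{H}^{n+1}$ with the closed unit ball $\overline{\mathbb{B}}$ of $\mathbb{R}^{n+1}$ using the Beltrami-Klein model. We denote the hyperbolic distance by $d$ and the full isometry group by $G$. By a **convex set** we mean a closed, convex, proper subset $K$ of $\mathbb{H}^{n+1}$ of dimension at least $n$. We call it **flat** when its dimension is $n$. We denote its closure in $\overline{\mathbb{B}}$ by $\overline K$, and we set $\partial_\infty K:=\overline K\setminus K$.

When $K$ is not flat, $\Sigma K$ denotes the boundary of $\overline K$ in $\mathbb{R}^{n+1}$. When $K$ is flat, $\Sigma K$ denotes the union of two copies of $\overline K$, one for each side of the hyperplane containing it, glued along their relative boundary. In both cases $\Sigma K$ is a topological $n$-sphere, oriented by its outer side, with a natural map $p:\Sigma K\to\overline K$. Setting $\partial K:=p^{-1}(K)$, we have

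$$\Sigma K=\partial K\sqcup\partial_\infty K.\tag{1.1}$$

The length of a path in $\partial K$ is that of its image under $p$. We usually write $x$ in place of $p(x)$.

**Definition 1.2.1**

*A **boundary map** between convex sets $K$ and $K'$ is a homeomorphism $f:\Sigma K\to\Sigma K'$ such that $f(\partial K)=\partial K'$. We say that*

*(1) $f$ has **distortion** at most $\epsilon$ whenever it multiplies the length of every path in $\partial K$ by a factor in $[e^{-\epsilon},e^\epsilon]$; and*

*(2) $f$ is **null at infinity** whenever the graph of its restriction to $\partial_\infty K$ has zero $n$-dimensional Hausdorff measure in $\mathbb{S}^n\times\mathbb{S}^n$.*

**Theorem 1.2.2, Rigidity of convex hypersurfaces**

*Every boundary map which has zero distortion and is null at infinity is induced by a unique isometry of $\mathbb{H}^{n+1}$.*

**Remark 1.2.1.** Theorem 1.2.2 is proven in Section 3.3. Some condition at infinity is needed, as is shown by two wedges with different dihedral angles. Condition (2) holds whenever $\partial_\infty K$ has zero measure and $f$ agrees there with a quasiconformal map (see Lemma 4.1.1).

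**Remark 1.2.2.** For compact $K$, this is the hyperbolic form of the rigidity theorem of Cauchy and Pogorelov [16]. It is due to Milka for $n=2$ and to Borisenko, following Senkin, for $n\geq3$ (see [1] and [2]). Unbounded convex sets in $\mathbb{H}^3$ are treated by Luo-Luo-Rao [12] when the ideal boundary has zero length, and by Zhao [24] when it consists of countably many points and round disks.

The proof can be made quantitative, with constants independent of the convex sets.

**Theorem 1.2.3, Uniform stability**

*There exists $\alpha=\alpha(n)>0$ and, for all $R>0$, there exist $\epsilon_0,C>0$, depending only on $n$ and $R$, with the following property. Let $K$ be unbounded, and let $f:\Sigma K\to\Sigma K'$ be a boundary map which is null at infinity and has distortion at most $\epsilon\leq\epsilon_0$. For all $x,y\in\partial K$ such that $d(x,y)\leq R$,*

$$|d(f(x),f(y))-d(x,y)|\leq C\epsilon^\alpha.\tag{1.2}$$

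**Remark 1.2.3.** Theorem 1.2.3 is proven in Section 3.4. The points $x$ and $y$ may lie on different components of $\partial K$. By Section 4.2, the theorem applies to the universal covers of kernels, with constants that depend on neither the topology nor the injectivity radius. For compact convex surfaces in $\mathbb{R}^3$, estimates of this type go back to Volkov (see the discussion in [17]).

**1.3 - Normal points.** Let $f$ be a boundary map. Consider the points $x$ for which $f(x)$ lies on an outward normal ray of $K$ at $x$, or $x$ lies on an outward normal ray of $K'$ at $f(x)$. These are the fixed points of the compositions of $f$ and $f^{-1}$ with the closest point projections. When $f$ preserves lengths, these compositions are contractions, so each such point has index $1$.

A degree computation then shows that there are exactly two of these points, provided that $K'$ is in general position and $f$ has degree $(-1)^n$. For odd $n$ we therefore compare $K$ with a mirror image of $K'$. On the other hand, unless $f$ preserves all extrinsic distances, $K'$ can be moved so as to produce three such points.

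Playing three prescribed points against a total index of two is a classical idea for surfaces. It underlies Vekua's proof of infinitesimal rigidity [23] and the work of He-Schramm on circle domains [8]. Prosanov-Schlenker-Smith [18] have recently applied Vekua's argument to anti-de Sitter three-manifolds, disposing of the limit curve by a genericity argument, as we also do. What we add is the use of the two projections. This treats finite deformations directly, requires no smoothness, and works in every dimension.

## 2 - Convex sets.

**2.1 - The closest point projection.** Let $K$ be a convex set. We denote by $d_K$ the path distance of $\partial K$, which is infinite between distinct components. It induces the topology of $\partial K$, and its closed balls are compact.

The closest point projection extends to a continuous retraction $\pi:\overline{\mathbb{B}}\to\overline K$ which sends $\overline{\mathbb{B}}\setminus\overline K$ into $K$ (see [6]). It lifts to a continuous map

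$$\hat\pi:\overline{\mathbb{B}}\setminus\overline K\to\partial K,\tag{2.1}$$

where, in the flat case, $\hat\pi(y)$ lies on the side facing $y$. A **normal** at $x\in\partial K$ is a unit vector $\nu$ at $x$ such that $\hat\pi(\mathrm{Exp}(r\nu))=x$ for all $r>0$. Every point of $\partial K$ has a normal. Every $y\in\mathbb{H}^{n+1}\setminus K$ is of the form $\mathrm{Exp}(r\nu)$, where $r=d(y,K)$ and $\nu$ is a normal at $\hat\pi(y)$.

We carry out metric computations in the hyperboloid model. Here $\mathrm{Exp}(r\nu)=\cosh(r)x+\sinh(r)\nu$, and every normal $\nu$ satisfies $\langle\nu,z\rangle\leq0$ for all $z\in K$. In particular, for all $y\in\mathbb{H}^{n+1}$,

$$\sinh d(y,K)\geq\langle y,\nu\rangle.\tag{2.2}$$

**Lemma 2.1.1**

*For $i\in\{1,2\}$, let $\nu_i$ be a normal at $x_i\in\partial K$, let $r_i\geq0$, and set $y_i:=\mathrm{Exp}(r_i\nu_i)$. With $\ell:=d(x_1,x_2)$,*

$$\cosh d(y_1,x_2)\geq\cosh(r_1)\cosh(\ell),\ \text{and}\tag{2.3}$$

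$$\cosh d(y_1,y_2)-1\geq\cosh(r_1)\cosh(r_2)(\cosh(\ell)-1).\tag{2.4}$$

*In particular, if a path of length $L$ remains at distance at least $r>0$ from $K$, then its image under $\hat\pi$ has length at most $L/\cosh(r)$.*

**Proof:** The first inequality follows from $\langle\nu_1,x_2\rangle\leq0$. For the second, we may suppose that $\ell>0$. Let $u_i$ be the unit vector at $x_i$ pointing towards the other point, and write $\nu_i=c_iu_i+w_i$ with $w_i\perp u_i$. Since $c_i\leq0$ and $\langle u_1,u_2\rangle=-\cosh(\ell)$, we have $\langle\nu_1,\nu_2\rangle\leq\langle w_1,w_2\rangle\leq1$. Thus

$$-\langle y_1,y_2\rangle\geq\cosh(r_1)\cosh(r_2)\cosh(\ell)-\sinh(r_1)\sinh(r_2),$$

and (2.4) follows because $\cosh(r_1-r_2)\geq1$. The last assertion follows upon applying (2.4) to fine subdivisions of the path. $\square$

**Lemma 2.1.2**

*There exists $C=C(n)$ such that, for all $o\in\mathbb{H}^{n+1}$, all $s\in]0,1]$, and every family $(x_j)$ of points of $\partial K$ which is $s$-separated for $d_K$,*

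$$\sum_je^{-nd(o,x_j)}\leq Cs^{-n}.\tag{2.5}$$

**Proof:** Set $a:=s/5$ and choose a normal $\nu_j$ at $x_j$. Let $D_j\subseteq\mathbb{S}^n$ be the set of end points of those rays leaving $x_j$ whose initial vector $\nu$ makes an angle at most $a$ with $\nu_j$.

For $T>0$, rotating $\nu_j$ to $\nu$ yields a path from $\mathrm{Exp}(T\nu_j)$ to $\mathrm{Exp}(T\nu)$ of length at most $a\sinh(T)$. By (2.2), every point $y$ of this path satisfies $\sinh d(y,K)\geq\cos(a)\sinh(T)$. By Lemma 2.1.1, its projection has length at most $a/\cos(a)\leq 2a$. Letting $T$ tend to infinity, we see that $\hat\pi(D_j)$ lies within $d_K$-distance $2s/5$ of $x_j$.

The sets $D_j$ are therefore pairwise disjoint. The visual measure of $D_j$ from $x_j$ is at least a constant multiple of $s^n$, and its visual measure from $o$ is at least $e^{-nd(o,x_j)}$ times this. The result follows. $\square$

**2.2 - Coincidences.** Let $f:\Sigma K\to\Sigma K'$ be a boundary map. For $g\in G$, we denote by $gf$ the induced boundary map from $K$ to $gK'$. Its degree is that of $f$ when $g$ preserves orientation, and is the opposite otherwise. A **coincidence** of $f$ is a point $x\in\Sigma K$ such that $x$ and $f(x)$ have the same image in $\overline{\mathbb{B}}$.

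Let $\mu$ denote the Haar measure of $G$. Since $G$ is unimodular, we may normalise $\mu$ so that, for every $b\in\mathbb{H}^{n+1}$, its image under $g\mapsto gb$ is the hyperbolic volume.

**Lemma 2.2.1**

*If $f$ is null at infinity then, for almost all $g\in G$, $gf$ has no coincidence in $\partial_\infty K$.*

**Proof:** Let $Q\subseteq G$ be compact. Its elements are uniformly Lipschitz on $\mathbb{S}^n$. Since the maps $g\mapsto gb$, for $b\in\mathbb{S}^n$, form a compact family of submersions, there exists $C$ such that, for all $a,b\in\mathbb{S}^n$ and all $s>0$,

$$\mu\{g\in Q\ |\ \|a-gb\|\leq s\}\leq Cs^n.$$

Cover the graph of $f|_{\partial_\infty K}$ by sets of diameters $s_j$. The set of $g\in Q$ for which $gf$ has a coincidence at infinity then has measure at most $C'\sum s_j^n$, which can be made arbitrarily small. $\square$

**Lemma 2.2.2**

*There exists $C=C(n)$ such that, if $f$ has distortion at most $\log(2)$, then, for all $o\in\mathbb{H}^{n+1}$ and all $s\in]0,1]$,*

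$$\mu\{g\in G\ |\ d(o,go)\leq1\text{ and }d(x,gf(x))\leq s\text{ for some }x\in\partial K\}\leq Cs.\tag{2.6}$$

*In particular, for almost all $g\in G$, $gf$ has no coincidence in $\partial K$.*

**Proof:** Fix $a,b\in\mathbb{H}^{n+1}$. Given that $gb=a'$, the point $go$ is uniformly distributed over a sphere centred on $a'$. The proportion of any such sphere lying in the unit ball about $o$ is at most a constant multiple of $e^{-nd(o,a')}$. Integrating over $a'$ yields

$$\mu\{g\ |\ d(o,go)\leq1,\ d(a,gb)\leq4s\}\leq C's^{n+1}e^{-nd(o,a)}.$$

Let $(x_j)$ be a maximal $s$-separated family for $d_K$. If $d(x,gf(x))\leq s$ for some $x$, then $d(x_j,gf(x_j))\leq4s$ for some $j$. Summing over $j$ and using Lemma 2.1.2, we obtain (2.6). The last assertion follows upon letting $s$ tend to zero and replacing $f$ by $g_kf$ for a dense sequence $(g_k)$ in $G$. $\square$

## 3 - Normal points.

**3.1 - The fixed point index.** We use the index of [4], Sections VII.5 and VII.6. Let $Y$ be a euclidean neighbourhood retract, such as a closed ball or an open subset of a sphere. Let $U\subseteq Y$ be open, and let $F:U\to Y$ be continuous with compact fixed point set. The integer $\mathrm{Ind}(F)$ has the following properties.

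(1) It depends only on the germ of $F$ along the fixed point set, and it is additive over disjoint open sets.

(2) It is invariant under homotopies, over possibly varying domains, whose total fixed point set is compact.

(3) When $Y$ is open in euclidean space, it is the degree of $\mathrm{Id}-F$ over the origin.

(4) When $F$ takes values in a euclidean neighbourhood retract $Z\subseteq Y$, it equals the index of $F:U\cap Z\to Z$.

(5) When $U=Y$ and $F(Y)$ is contained in a compact subset $Z$ of $Y$, it is the Lefschetz number of $F|_Z$.

**Lemma 3.1.1**

*Let $K$ be a convex set, and let $\phi:\Sigma K\to\overline{\mathbb{B}}$ be a continuous map such that $\phi(x)\neq p(x)$ for all $x$. The map $\hat\pi\circ\phi$, defined over $\phi^{-1}(\overline{\mathbb{B}}\setminus\overline K)$, has compact fixed point set, and*

$$\mathrm{Ind}(\hat\pi\circ\phi)=1-\mathrm{Deg}\left(\frac{p-\phi}{\|p-\phi\|}:\Sigma K\to\mathbb{S}^n\right).\tag{3.1}$$

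**Proof:** If $x$ is a limit of fixed points, then $\pi(\phi(x))=p(x)\neq\phi(x)$. Thus $\phi(x)\notin\overline K$, and $x$ is itself a fixed point. This proves compactness. The same argument shows that both sides of (3.1) are invariant under homotopies of $\phi$ through maps satisfying the hypothesis.

Suppose first that $K$ is not flat, and set $B:=\overline K$. Extend $\phi$ to a continuous map $\Phi:B\to\overline{\mathbb{B}}$. By (5), the map $\pi\circ\Phi:B\to B$ has index $1$. Its fixed points are of two kinds.

Those satisfying $\Phi(x)=x$ lie in the interior of $B$, and $\pi\circ\Phi=\Phi$ near them. By (3), they contribute the degree appearing in (3.1).

The others lie in the open set $\Phi^{-1}(\overline{\mathbb{B}}\setminus B)$, which $\pi\circ\Phi$ maps into the boundary of $B$. By (4), they contribute $\mathrm{Ind}(\hat\pi\circ\phi)$.

This proves (3.1) in this case. We have used only that $B\subseteq\overline{\mathbb{B}}$ is a compact convex set with non-empty interior, and that $\pi$ is a retraction onto $B$ sending the complement of $B$ into its boundary.

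Suppose now that $K$ is flat. Choose euclidean coordinates $(y,z)\in\mathbb{R}^n\times\mathbb{R}$ in which $\overline K\subseteq\{z=0\}$. For $y\in\overline K$, let $u(y)$ be the euclidean distance to the relative boundary of $\overline K$, and extend $u$ by zero. For small $t>0$,

$$B_t:=\{(y,z)\ |\ y\in\overline K,\ |z|\leq tu(y)\}$$

is a compact convex subset of $\overline{\mathbb{B}}$ with non-empty interior. Let $\sigma_t$ be the obvious homeomorphism from $\Sigma K$ onto its boundary. Define $\kappa_t:\overline{\mathbb{B}}\to\overline{\mathbb{B}}$ by

$$\kappa_t(y,z):=(y,\mathrm{sgn}(z)\max(|z|-tu(y),0)),$$

so that $\kappa_t^{-1}(\overline K)=B_t$. The map equal to the identity on $B_t$ and to $\sigma_t\circ\hat\pi\circ\kappa_t$ elsewhere is a continuous retraction of the above type. As $t$ tends to zero, $\sigma_t$ tends uniformly to $p$, and $\kappa_t$ tends uniformly to the identity. For small $t$, the first part of the proof thus applies to $\phi\circ\sigma_t^{-1}$ and yields

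$$\mathrm{Ind}(\hat\pi\circ\kappa_t\circ\phi)=1-\mathrm{Deg}\left(\frac{\sigma_t-\phi}{\|\sigma_t-\phi\|}\right).$$

The result follows by homotopy invariance. $\square$

**3.2 - Counting normal points.** Let $f:\Sigma K\to\Sigma K'$ be a boundary map, and let $p'$ and $\hat\pi'$ denote the maps associated to $K'$. Consider

$$F:=\hat\pi\circ p'\circ f\quad\text{and}\quad F':=\hat\pi'\circ p\circ f^{-1},\tag{3.2}$$

each over the open set where it is defined. We call $x$ an **outer point** of $f$ whenever $F(x)=x$, and an **inner point** whenever $F'(f(x))=f(x)$. A **normal point** is a point which is outer or inner. Normal points lie in $\partial K$. The **height** of a normal point $x$ is the positive number $d(x,f(x))$.

**Lemma 3.2.1**

*Let $f$ have distortion at most $\epsilon$, and let $x$ be a normal point whose height $r$ satisfies $\cosh(r)>e^\epsilon$. The corresponding fixed point of $F$ or $F'$ is isolated and has index $1$. In particular, every neighbourhood of $x$ contains a normal point of $gf$ for all $g$ sufficiently close to the identity.*

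**Proof:** By symmetry, we may suppose that $x$ is outer. Choose $s>0$ so small that $e^\epsilon s<r$ and

$$\theta:=e^\epsilon/\cosh(r-e^\epsilon s)<1.$$

Let $V$ be the open $d_K$-ball of radius $s$ about $x$. Since $f(V)$ lies at distance at least $r-e^\epsilon s$ from $K$, Lemma 2.1.1 yields, for all $y\in V$,

$$d_K(F(y),x)\leq\theta d_K(y,x).$$

Thus $x$ is the only fixed point in $V$, and $F$ maps $V$ into the compact ball $Z$ of radius $\theta s$. Some iterate of $F$ maps $Z$ into a contractible neighbourhood of $x$ in $Z$. It follows that $F$ acts nilpotently on the reduced homology of $Z$, so that its Lefschetz number is $1$. The first assertion follows by (5), and the second by (2). $\square$

**Theorem 3.2.2, Two normal points**

*Let $f$ be a boundary map of degree $(-1)^n$ and distortion at most $\epsilon$. Suppose that $f$ has no coincidence in $\partial_\infty K$, and that $\cosh d(x,f(x))>e^\epsilon$ for all $x\in\partial K$. Then*

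$$\#\{\text{outer points}\}+\#\{\text{inner points}\}=2.\tag{3.3}$$

**Proof:** By hypothesis, $f$ has no coincidences. Let $\delta$ and $\delta'$ be the degrees of the normalisations of $p-p'\circ f$ and $p'-p\circ f^{-1}$. We have

$$(p'-p\circ f^{-1})\circ f=-(p-p'\circ f).$$

Since the antipodal map of $\mathbb{S}^n$ has degree $(-1)^{n+1}$, it follows that $\delta'=-\delta$. By Lemma 3.1.1,

$$\mathrm{Ind}(F)+\mathrm{Ind}(F')=(1-\delta)+(1-\delta')=2.$$

By Lemma 3.2.1, every fixed point contributes $1$ to this sum. $\square$

**3.3 - Rigidity.** We say that points of $\partial K$ are **separated** whenever their images under $p$ are pairwise distinct, and so too are their images under $p'\circ f$. Since $p$ and $p'$ are at most two-to-one, any given point is separated from all but finitely many others.

Let $x_1$, $x_2$ and $x_3$ be separated points. Choose normals $\nu_i$ to $K$ at $x_i$ and $\nu_i'$ to $K'$ at $f(x_i)$. For $r\in\mathbb{R}$, set $r^\pm:=\max(\pm r,0)$ and

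$$a_i(r):=\mathrm{Exp}(r^+\nu_i),\qquad a_i'(r):=\mathrm{Exp}(r^-\nu_i').\tag{3.4}$$

If $g\in G$ satisfies $ga_i'(r)=a_i(r)$ for some $r\neq0$, then $x_i$ is a normal point of $gf$ of height $|r|$. It is outer when $r>0$ and inner when $r<0$. Define

$$\Delta_{ij}(r_i,r_j):=d(a_i(r_i),a_j(r_j))-d(a_i'(r_i),a_j'(r_j)).\tag{3.5}$$

This function is $1$-Lipschitz in each variable. By (2.3), and since $\log\circ\cosh$ is increasing and $1$-Lipschitz over $[0,\infty[$, for all $s>0$,

$$\Delta_{ij}(s,0)\geq\Delta_{ij}(0,0)+\log\cosh(s),\qquad\Delta_{ij}(0,-s)\leq\Delta_{ij}(0,0)-\log\cosh(s).\tag{3.6}$$

**Lemma 3.3.1**

*There exist $(r_1,r_2,r_3)\in\mathbb{R}^3$ and $g\in G$ such that $gf$ has degree $(-1)^n$ and $ga_i'(r_i)=a_i(r_i)$ for all $i$.*

**Proof:** By (2.4) and the triangle inequality, $d(a_i(r_i),a_j(r_j))-r_i^+-r_j^+$ is bounded, and so too is $d(a_i'(r_i),a_j'(r_j))-r_i^--r_j^-$. The map $(\Delta_{12},\Delta_{23},\Delta_{13})$ is therefore of the form $L+E$, where $E$ is bounded and continuous, and

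$$L(r_1,r_2,r_3):=(r_1+r_2,r_2+r_3,r_1+r_3).$$

Since $L$ is invertible, Brouwer's theorem provides a fixed point of $-L^{-1}E$, that is, a common zero of the $\Delta_{ij}$. The triples $(a_i(r_i))$ and $(a_i'(r_i))$ are then congruent by some $g\in G$. Since $n\geq2$, the first triple lies in a hyperplane. Composing $g$ with the reflection in this hyperplane if necessary, we obtain the required degree. $\square$

**Proof of Theorem 1.2.2:** We first observe that, if $gf$ has degree $(-1)^n$, then it does not have three distinct normal points. Otherwise, by Lemma 3.2.1, the same would hold for all isometries close to $g$. By Lemmas 2.2.1 and 2.2.2, one of these yields a map without coincidences, contradicting Theorem 3.2.2.

Let $x_1$, $x_2$ and $x_3$ be separated, and let $(r_1,r_2,r_3)$ and $g$ be as in Lemma 3.3.1. We claim that every $r_i$ vanishes. By the preceding paragraph, at least one does.

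Suppose that exactly one vanishes, say $r_3$. Then $gf(x_3)=x_3$ and, for small $s>0$, an isometry $h$ close to the identity sends this point to $a_3(s)$. Thus $x_3$ is a normal point of $hgf$. By Lemma 3.2.1, $hgf$ also has normal points near $x_1$ and $x_2$, which is absurd.

Suppose that exactly two vanish, say $r_2$ and $r_3$, so that $\Delta_{23}(0,0)=0$. By (3.6), for all $s>0$, $\Delta_{23}$ vanishes at some interior point $(\tilde r_2,\tilde r_3)$ of the segment joining $(s,0)$ to $(0,-s)$. Both coordinates of this point are non-zero. The pairs

$$(ga_2'(\tilde r_2),ga_3'(\tilde r_3))\quad\text{and}\quad(a_2(\tilde r_2),a_3(\tilde r_3))$$

are congruent, and both tend to $(x_2,x_3)$ as $s$ tends to zero. For small $s$, an isometry $h$ close to the identity thus sends the first pair to the second. Then $x_2$ and $x_3$ are normal points of $hgf$, and there is a third near $x_1$. This is again absurd, and the claim follows.

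Consequently $d(f(x_1),f(x_2))=d(x_1,x_2)$ for all separated pairs, and thus for all pairs of points of $\partial K$. There therefore exists $g\in G$ such that $p'\circ f=g\circ p$ over $\partial K$. Since $f$ is null at infinity, $\partial_\infty K$ has zero measure. Thus $\partial K$ is dense in $\Sigma K$, and the relation holds everywhere. Taking convex hulls yields $gK=K'$.

If $K$ is not flat, then $g$ induces $f$. If $K$ is flat, then $f$ and the map induced by $g$ either agree or differ by the exchange of the two sides, and in the second case we compose $g$ with a reflection. Finally, only the identity acts trivially on $\Sigma K$, and uniqueness follows. $\square$

**3.4 - Stability.** In this section, $c$, $C$ and the constants implied by the notation $O(\cdot)$ are positive and depend only on $n$ and $R$. Let $o$ be the origin of the hyperboloid model, and let $G_\delta$ be the set of exponentials of those matrices in the Lie algebra of $G$ which have norm at most $\delta$. We first quantify Lemma 3.2.1.

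**Lemma 3.4.1**

*There exist $c$ and $C$ with the following property. Let $r\in]0,1]$, let $f$ be a boundary map of distortion at most $\epsilon\leq cr^2$, and let $x$ be a normal point of $f$ of height at least $r$ such that $d(o,x)\leq R+2$. If $\delta\leq cr^3$ and $h\in G_\delta$, then $hf$ has a normal point within $d_K$-distance $C\delta/r^2$ of $x$.*

**Proof:** Let $(h_\tau)_{\tau\in[0,1]}$ be the exponential path from the identity to $h$. Suppose first that $x$ is outer, so that $f(x)=\mathrm{Exp}(t\nu)$ for some normal $\nu$ at $x$ and some $t\geq r$. The path $\tau\mapsto h_\tau f(x)$ has length $O(\delta\cosh(t))$ and, provided that $c$ is small,

$$\langle h_\tau f(x),\nu\rangle\geq\sinh(t)-O(\delta\cosh(t))\geq\sinh(t)/2.$$

Let $F$ be the map associated to $hf$ by (3.2). By (2.2) and Lemma 2.1.1,

$$d(hf(x),K)\geq r/2\quad\text{and}\quad d_K(x,F(x))=O(\delta).\tag{3.7}$$

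It follows that $F$ is defined over the closed $d_K$-ball of radius $r/8$ about $x$. It multiplies the lengths of paths in this ball by at most

$$e^\epsilon/\cosh(r/4)\leq1-r^2/64.$$

Take a path of length $O(\delta)$ from $x$ to $F(x)$. By induction, its successive images under $F$ remain in this ball and have total length $O(\delta/r^2)$, which is less than $r/8$ when $c$ is small. Their concatenation converges to the required fixed point.

Suppose now that $x$ is inner. The inner points of $hf$ correspond to the fixed points of $\hat\pi'\circ h^{-1}\circ p\circ f^{-1}$. The path $\tau\mapsto h_\tau^{-1}x$ has length $O(\delta)$ and starts at distance at least $r$ from $K'$. The analogue of (3.7) thus holds at $f(x)$, and we conclude as before. $\square$

**Proof of Theorem 1.2.3:** We may suppose that $\epsilon\leq1/4$. Denote the two points by $x_1$ and $x_2$, and place the origin at $x_1$. By continuity, upon increasing $R$ slightly, we may suppose that they are separated.

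Every component of $\partial K$ is unbounded, since a bounded one would be open and closed in $\Sigma K$. We may thus choose $x_3$, separated from $x_1$ and $x_2$, such that $R+1\leq d(x_1,x_3)\leq R+2$. In particular, $d(x_2,x_3)\geq1$. Let $(r_1,r_2,r_3)$ and $g$ be as in Lemma 3.3.1, and set $m:=\mathrm{Dim}(G)$. It suffices to show that there exists $\eta_0=\eta_0(n,R)>0$ such that

$$0<\eta\leq\eta_0,\quad|\Delta_{12}(0,0)|\geq2\eta\quad\Rightarrow\quad\epsilon\geq c\eta^{4536m}.\tag{3.8}$$

Let $\eta$ satisfy the hypotheses of (3.8). Then $d_K(x_i,x_j)\geq\eta$ for all $i\neq j$. Since $\Delta_{12}(r_1,r_2)=0$, upon exchanging the indices $1$ and $2$ if necessary, $|r_1|\geq\eta$. For some $\lambda\in\{\eta,\eta^9,\eta^{81}\}$, no $|r_i|$ lies in $]\lambda^9,\lambda[$. We call the index $i$ **small** whenever $|r_i|\leq\lambda^9$. The index $1$ is not small. Set $s:=\lambda^4$.

We claim that there exists $h_1\in G_{Cs}$ such that, for every small index $i$, $x_i$ is a normal point of $h_1gf$ of height at least $\lambda^9$. If no index is small, we take the identity. If only $i$ is small, we take the transvection sending $gf(x_i)$ to $a_i(s)$.

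If both $2$ and $3$ are small, then $|\Delta_{23}(0,0)|\leq2\lambda^9$. By (3.6), provided that $\eta_0$ is small,

$$\Delta_{23}(s,0)\geq s^2/4\quad\text{and}\quad\Delta_{23}(0,-s)\leq-s^2/4.$$

By the Lipschitz property, $\Delta_{23}$ has a zero $(\tilde r_2,\tilde r_3)$ on the segment joining these points such that $|\tilde r_2|,|\tilde r_3|\geq s^2/8\geq\lambda^9$. As in Section 3.3, we obtain two congruent pairs of points, each within $O(s)$ of $(x_2,x_3)$. Since $d(x_2,x_3)\geq1$, some element $h_1$ of $G_{Cs}$ sends the first to the second. This proves the claim.

We may suppose that $\epsilon\leq\lambda^{19}$, for otherwise (3.8) holds. Set $\delta:=\lambda^{28}$, and let $h\in G_\delta$. When $i$ is small, we apply Lemma 3.4.1 to the map $h_1gf$ and the isometry $h$, with $r=\lambda^9$. When $i$ is not small, we apply it to the map $gf$ and the isometry $hh_1$, with $r=\lambda$. In both cases, $hh_1gf$ has a normal point within $d_K$-distance $O(\lambda^2)$ of $x_i$. Since $\lambda\leq\eta\leq\eta_0$, these three points are distinct.

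By Theorem 3.2.2 and Lemma 2.2.1, for almost all $h\in G_\delta$, there exists $x\in\partial K$ such that $\cosh d(x,hh_1gf(x))\leq e^\epsilon$. This distance is then at most $2\sqrt\epsilon$. By Lemma 2.2.2,

$$c\delta^m\leq\mu(G_\delta)\leq C\sqrt\epsilon.$$

Since $\delta\geq\eta^{81\cdot28}$, this proves (3.8). $\square$

## 4 - Behaviour at infinity.

**4.1 - Quasiconformal maps.** We first give a criterion for nullity which involves no group action.

**Lemma 4.1.1**

*If $E\subseteq\mathbb{S}^n$ is compact and of zero Lebesgue measure, and if $\Phi$ is a quasiconformal homeomorphism of $\mathbb{S}^n$, then the graph of $\Phi|_E$ has zero $n$-dimensional Hausdorff measure.*

**Proof:** Since $n\geq2$, $\Phi$ is quasisymmetric and preserves null sets (see [22]). Let $(B_j)$ be a maximal family of disjoint balls of radius $\rho$ centred on $E$. The balls $2B_j$ cover $E$ and, by quasisymmetry,

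$$\mathrm{Diam}(2B_j\times\Phi(2B_j))^n\leq C(\mathrm{Vol}(B_j)+\mathrm{Vol}(\Phi(B_j))).$$

The sum over $j$ is at most $C(\mathrm{Vol}(E_\rho)+\mathrm{Vol}(\Phi(E_\rho)))$, where $E_\rho$ is the $\rho$-neighbourhood of $E$. This tends to zero with $\rho$. $\square$

**4.2 - Geometrically finite groups.** Let $\Gamma\subseteq G$ be a non-elementary, geometrically finite group with limit set $\Lambda$. Let $K$ be a $\Gamma$-invariant convex set which either has compact quotient or is the convex hull of $\Lambda$. In both cases, $\partial_\infty K=\Lambda\neq\mathbb{S}^n$. Let $P$ be the set of parabolic fixed points of $\Gamma$, which is empty in the first case. We recall the following facts.

(A) The set $P$ consists of finitely many orbits. There exists a $\Gamma$-invariant family $(B_q)_{q\in P}$ of pairwise disjoint closed horoballs centred on its points. For every such family, $\Gamma$ acts cocompactly on the complement in $K$ of their interiors (see [3]).

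(B) Place $q\in P$ at infinity in the upper half-space model $\mathbb{R}^n\times]0,\infty[$. There exists an affine subspace $L\subseteq\mathbb{R}^n$ on which a finite-index subgroup $\Gamma_q$ of the stabiliser of $q$ acts cocompactly by translations, and $K$ lies above a bounded neighbourhood of $L$ (see [3]).

(C) Since $\Lambda\neq\mathbb{S}^n$, the series $\sum_{\gamma\in\Gamma}e^{-nd(o,\gamma o)}$ converges for all $o$ (see [15]).

(D) If an isomorphism between two non-elementary geometrically finite groups matches their parabolic elements, then it is induced by an equivariant homeomorphism of their limit sets (Tukia [21], Theorem 3.3).

Let $(\Gamma',K')$ be a second such pair, with limit set $\Lambda'$, and let $\theta:\Gamma\to\Gamma'$ be an isomorphism. Let $f:\partial K\to\partial K'$ be a $\theta$-equivariant homeomorphism which multiplies lengths by factors in $[e^{-\epsilon},e^\epsilon]$.

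**Lemma 4.2.1**

*There exists a $\theta$-equivariant homeomorphism $\Phi:\Lambda\to\Lambda'$. For every $q\in P$ and every horoball $B'$ centred on $\Phi(q)$, there exists a horoball $B$ centred on $q$ such that $f$ maps $\partial K\cap B$ into $B'$.*

**Proof:** Place $q\in P$ at infinity, and let $\gamma\in\Gamma_q$ be parabolic. In coordinates adapted to $L$, it has the form

$$(y_1,y_2,t)\mapsto(y_1+b,Ay_2,t),$$

with $A$ orthogonal. Let $x\in\partial K$ have last coordinate $t$, let $\nu$ be a normal at $x$, and set $z:=\mathrm{Exp}(\nu)$. By (B), there exists $C$ such that, for all $l$,

$$d(z,\gamma^lz)\leq\frac{C}{t}\big(\|lb\|+(1+t)\|A^l-\mathrm{Id}\|\big).$$

Given $\eta\in]0,1[$, we choose $l\geq1$ with $A^l$ close to the identity, and then $t_0$ large, so that the right-hand side is less than $\eta$ for all $t\geq t_0$. The segment from $z$ to $\gamma^lz$ then avoids $K$, and its projection joins $x$ to $\gamma^lx$. Consequently, for all $x\in\partial K$ in the horoball $\{t\geq t_0\}$,

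$$d(f(x),\theta(\gamma)^lf(x))\leq e^\epsilon\eta.\tag{4.1}$$

We now show that $\theta(\gamma)$ is parabolic. It has infinite order, so it suffices to show that it is not loxodromic. If $\mathrm{Dim}(L)<n$, then every horoball centred on $q$ meets $\partial K$, and this follows from (4.1). If $\mathrm{Dim}(L)=n$, then $\theta(\gamma)$ lies in a discrete group isomorphic to $\mathbb{Z}^n$, and such a group has no loxodromic elements, since $n\geq2$.

Every parabolic element of $\Gamma$ has a power in some $\Gamma_q$, and the same reasoning applies to $\theta^{-1}$. Thus (D) provides $\Phi$.

Finally, $\theta(\gamma)$ fixes $\Phi(q)$. With this point at infinity, the non-trivial powers of $\theta(\gamma)$ move all points through a euclidean distance which is bounded away from zero. When $\eta$ is small, (4.1) therefore implies that $f(x)\in B'$. $\square$

Fix $o\in K$ and $o'\in K'$. For every sequence $(\gamma_k)$ in $\Gamma$ and all $\xi\in\Lambda$,

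$$\gamma_ko\to\xi\quad\Rightarrow\quad\theta(\gamma_k)o'\to\Phi(\xi).\tag{4.2}$$

To see this, let $\xi'$ be a limit point of $(\theta(\gamma_k)o')$. Along a subsequence, $\gamma_k$ and $\theta(\gamma_k)$ converge to the constants $\xi$ and $\xi'$, each away from one point of $\mathbb{S}^n$. Since $\Lambda$ is infinite, equivariance of $\Phi$ yields $\xi'=\Phi(\xi)$.

**Lemma 4.2.2**

*The maps $f$ and $\Phi$ together define a boundary map from $K$ to $K'$.*

**Proof:** Since $\Sigma K$ is compact, it suffices to show that, if $x_k\in\partial K$ tends to $\xi\in\Lambda$, then a subsequence of $(f(x_k))$ tends to $\Phi(\xi)$. By Lemma 4.2.1, we may choose the families of horoballs in (A) so that $f$ maps $\partial K\cap B_q$ into $B'_{\Phi(q)}$ for all $q\in P$. After extraction, there are three cases.

Suppose that no $x_k$ lies in any of these horoballs. Then $x_k=\gamma_ky_k$, where $(y_k)$ remains in a compact set, and the assertion follows from (4.2).

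Suppose that $x_k\in B_{q_k}$, where the $q_k$ are distinct. By disjointness, the euclidean diameters of $B_{q_k}$ and $B'_{\Phi(q_k)}$ tend to zero. Thus $q_k$ tends to $\xi$, and $f(x_k)$ tends to $\Phi(\xi)$.

Suppose finally that every $x_k$ lies in the same horoball $B_q$. Then $\xi=q$. The sequence $(f(x_k))$ leaves every compact set whilst remaining in $B'_{\Phi(q)}$, and therefore tends to $\Phi(q)$. $\square$

**Lemma 4.2.3**

*This boundary map is null at infinity.*

**Proof:** For $R\in\mathbb{N}$ and $\gamma\in\Gamma$, let $S_R(\gamma)$ be the set of pairs $(\xi,\xi')\in\mathbb{S}^n\times\mathbb{S}^n$ such that the ray from $o$ to $\xi$ passes within distance $R$ of $\gamma o$, and the ray from $o'$ to $\xi'$ passes within distance $R$ of $\theta(\gamma)o'$. We have

$$\mathrm{Diam}(S_R(\gamma))^n\leq C_R\big(e^{-nd(o,\gamma o)}+e^{-nd(o',\theta(\gamma)o')}\big).$$

By (C), this is summable over $\Gamma$. The set $Z_R$ of pairs lying in $S_R(\gamma)$ for infinitely many $\gamma$ thus has zero $n$-dimensional Hausdorff measure. Since $P$ is countable, it remains to show that, for all $\xi\in\Lambda\setminus P$, the pair $(\xi,\Phi(\xi))$ lies in some $Z_R$.

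The ray from $o$ to $\xi$ lies in $K$ and is outside the horoballs at arbitrarily large times. By (A), it passes within bounded distance of $\gamma_ko$ for some sequence $(\gamma_k)$ of distinct elements. After extraction, $\gamma_k^{-1}\xi$ and $\gamma_k^{-1}o$ converge to distinct points $a$ and $b$ of $\Lambda$. By equivariance and (4.2), $\theta(\gamma_k)^{-1}\Phi(\xi)$ and $\theta(\gamma_k)^{-1}o'$ converge to the distinct points $\Phi(a)$ and $\Phi(b)$. The ray from $o'$ to $\Phi(\xi)$ therefore passes within bounded distance of $\theta(\gamma_k)o'$ for all $k$, as required. $\square$

**Theorem 4.2.4**

*If $f$ preserves lengths, then it is induced by an isometry $g\in G$ such that $gK=K'$ and $\theta(\gamma)=g\gamma g^{-1}$ for all $\gamma\in\Gamma$.*

**Proof:** By Lemmas 4.2.2 and 4.2.3, Theorem 1.2.2 applies and provides $g$. For all $\gamma$, the isometries $g\gamma$ and $\theta(\gamma)g$ induce the same map over $\Sigma K$, and are thus equal. $\square$

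**Proof of Theorem 1.1.2:** Let $K$ and $K'$ be the preimages of $N$ and $N'$. The homotopy equivalence lifts to a map which is equivariant under an isomorphism $\theta:\Gamma\to\Gamma'$. Lifting the homotopy, we obtain a $\theta$-equivariant lift $\partial K\to\partial K'$ of $f$. It covers a homeomorphism and is bijective on fibres, so it is a homeomorphism, and it preserves lengths. The isometry given by Theorem 4.2.4 descends to the required isometry from $M$ onto $M'$. $\square$

**Remark 4.2.1.** For manifolds of finite volume, the boundary of the Nielsen kernel is empty, and the corresponding statement is the Mostow-Prasad rigidity theorem (see [14]). Our argument neither uses nor reproves that result.

## A - Bibliography.

[1] Borisenko A. A., Rigidity of convex hypersurfaces in multidimensional spaces of constant curvature, arXiv:2406.15761

[2] Borisenko A. A., Local rigidity of convex hypersurfaces in spaces of constant curvature, arXiv:2505.18564

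[3] Bowditch B. H., Geometrical finiteness for hyperbolic groups, *J. Funct. Anal.*, **113**, (1993), 245–317

[4] Dold A., *Lectures on algebraic topology*, Springer-Verlag, (1972)

[5] Dular B., Schlenker J. M., Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core, arXiv:2612.00396

[6] Epstein D. B. A., Marden A., Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces, in *Analytical and geometric aspects of hyperbolic space*, Cambridge University Press, (1987), 113–253

[7] Gromov M., Thurston W. P., Pinching constants for hyperbolic manifolds, *Invent. Math.*, **89**, (1987), 1–12

[8] He Z. X., Schramm O., Fixed points, Koebe uniformization and circle packings, *Ann. Math.*, **137**, (1993), 369–406

[9] Johnson D., Millson J. J., Deformation spaces associated to compact hyperbolic manifolds, in *Discrete groups in geometry and analysis*, Birkhäuser, (1987), 48–106

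[10] Kapovich M., Kleinian groups in higher dimensions, arXiv:math/0701370

[11] Labourie F., Problème de Minkowski et surfaces à courbure constante dans les variétés hyperboliques, *Bull. Soc. Math. France*, **119**, (1991), 307–325

[12] Luo F., Luo Y., Rao Z., A rigidity theorem for convex sets in hyperbolic 3-space, arXiv:2602.23558

[13] Monclair D., Schlenker J. M., Tholozan N., Gromov-Thurston manifolds and anti-de Sitter geometry, arXiv:2310.12003

[14] Mostow G. D., *Strong rigidity of locally symmetric spaces*, Princeton University Press, (1973)

[15] Nicholls P. J., *The ergodic theory of discrete groups*, Cambridge University Press, (1989)

[16] Pogorelov A. V., *Extrinsic geometry of convex surfaces*, Amer. Math. Soc., (1973)

[17] Prosanov R., Rigidity of compact Fuchsian manifolds with convex boundary, arXiv:2007.14334

[18] Prosanov R., Schlenker J. M., Smith G., On $(2,1)$-dimensional anti-de Sitter spacetimes with convex boundary, arXiv:2610.05506

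[19] Schlenker J. M., Hyperbolic manifolds with convex boundary, *Invent. Math.*, **163**, (2006), 109–169

[20] Smith G., Möbius structures, hyperbolic ends and $k$-surfaces in hyperbolic space, arXiv:2104.03181

[21] Tukia P., On isomorphisms of geometrically finite Möbius groups, *Publ. Math. IHÉS*, **61**, (1985), 171–214

[22] Väisälä J., *Lectures on $n$-dimensional quasiconformal mappings*, Lecture Notes in Mathematics, **229**, Springer-Verlag, (1971)

[23] Vekua I. N., *Generalized analytic functions*, Pergamon Press, (1962)

[24] Zhao X., Rigidity theorems for the Weyl problem of convex surfaces in hyperbolic 3-space, arXiv:2606.15402
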